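# Non-uniqueness below $H^{1/2}$ for the periodic generalized KdV equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a real polynomial of degree at least four. We show that $u_t+u_{xxx}=\partial_xF(u)$ on the circle has initial data with a continuum of solutions. These solutions lie in $C_tH^s\cap C_tC^s$ for all $0<s<1/2$, and they are strong limits of smooth solutions. Such data are dense in $H^s$ for every $s<1/2$. Hence $1/2$ is the exact threshold for local well-posedness. The proof uses a normal form and a resonant phase shift to embed an infinite chain of rotors in the equation.

## 1. Introduction

Let $F$ be a real polynomial of degree $p$. We study real solutions of
$$u_t+u_{xxx}=\partial_xF(u),\qquad x\in\mathbb T=\mathbb R/2\pi\mathbb Z. \tag{1.1}$$

### Known results

Colliander, Keel, Staffilani, Takaoka and Tao [5] proved local well-posedness in $H^s$ for $s\ge1/2$. Molinet and Tanaka [10] proved unconditional well-posedness for $s>1/2$. Chapouto and Kishimoto [3] proved well-posedness in certain Fourier–Lebesgue spaces with more than half a derivative.

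For $p\geq 3$ and $s<1/2$ the flow is not analytic [5]. This does not decide well-posedness. The modified KdV equation has the same defect, yet it is well-posed below $H^{1/2}$ [12], and unconditionally so for $s\ge1/3$ [9].

For $p\ge4$, uniqueness and continuity of the flow just below $H^{1/2}$ have remained open. The best non-uniqueness result is due to Gismondi, Ma, Pathak and Radu [7]. For $F=\pm u^p$, $p\ge3$, they use convex integration to construct non-unique solutions in $C_tH^s$ for $s<\frac12-\frac1p$. Their solutions are not in $C_tL^p$, so the nonlinearity has to be interpreted in a generalized sense. They conjecture unconditional well-posedness for all $s\ge\frac12-\frac1p$.

### New results

Write $\langle n\rangle=1+|n|$, and let $\operatorname{av}f$ be the mean of $f$. Put $\|f\|_{\mathbb A^s}=\sum\langle n\rangle^s|\hat f(n)|$. Then $\mathbb A^s\subset H^s\cap C^s$ for $0<s<1$. Set $q=1$ if $p=4$, and $q=2$ if $p\ge5$.

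**Theorem 1.** *Let $p\ge4$, and let $\varphi$ be a real trigonometric polynomial with*
$$g_0:=\operatorname{av}F'''(\varphi)\ne0,\qquad h_0:=\operatorname{av}F^{(3+q)}(\varphi)\ne0. \tag{1.2}$$
*There is $T>0$ such that, for each $s_0<1/2$, every $\mathbb A^{s_0}$-neighbourhood of $\varphi$ contains a real $u_0\in\bigcap_{s<1/2}\mathbb A^s$, with the same mean as $\varphi$, for which the following hold.*

1. *Equation (1.1) has a continuum of distributional solutions on $[0,T]$ with datum $u_0$. Each is the limit of a sequence of smooth solutions in $C([0,T];\mathbb A^s)$, for all $s<1/2$.*
2. *Two of these solutions, $u$ and $\tilde u$, separate instantly: for every $t_0>0$ there are $t\le t_0$ and $n$ with $|\hat u(t,n)|\ne|\hat{\tilde u}(t,n)|$.*

Condition (1.2) holds after adding almost any constant to $\varphi$. This gives the following consequence.

**Corollary 2.** *Let $p\ge4$ and $s<1/2$. Uniqueness of bounded solutions in $C_tH^s$ fails for a dense set of data in $H^s$. There is no nonempty open subset of $H^s$, and no $t_0>0$, for which the smooth solution map extends continuously with values in $C([0,t_0];\mathcal D')$.*

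Thus the exponent $1/2$ in [5] and [10] is sharp, and the conjecture of [7] is false for every $p\ge4$. Since the moduli of the Fourier coefficients differ, no translation or phase renormalization restores uniqueness.

We do not address unconditional uniqueness at $s=1/2$. For $F=\pm u^4$, condition (1.2) excludes data of mean zero.

### Method

Oh [11] showed for KdV that, after a normal form, the rough part of a solution is a linear wave with a resonant phase shift, and the remainder is smoother. See also [1, 12]. For (1.1), the corresponding frequency shift of the mode $n$ is
$$-\tfrac12 n|\hat u(n)|^2\operatorname{av}F'''(u).$$
We prove a decomposition of this kind for sparse data and use the shift as an amplifier. Below $H^{1/2}$, it turns a tiny relative change of amplitude into a phase change of order one. Each rough mode therefore behaves like a rotor.

We couple the rotors so that, schematically,
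$$\ddot\theta_j=\lambda_j\cos\theta_j\,(1-\cos\theta_{j+1})+\lambda_j'\sin\theta_{j-1}\sin\theta_j,\qquad\lambda_j,\lambda'_j\to\infty .$$
This chain can stay near rest, or it can be set in motion instantly from $j=\infty$.

Our couplings generalize the quintuple $(6,N-4,-N-4,2N+1,-2N+1)$ of [5]. The idea of designing a frequency set that carries a prescribed model comes from [6]. Non-uniqueness that arrives from infinite frequency appears, in other settings, in [4, 8].

Apart from elementary number theory, we use two results.

* **Bombieri–Pila [2].** An absolutely irreducible plane curve of degree $d\ge2$ has $O_{d,\eta}(B^{1/d+\eta})$ integer points in a square of side $B$, for every $\eta>0$.
* **Local theory [10].** Equation (1.1) is locally well-posed in $H^s$ for $s\ge1$, for a time bounded below in terms of the $H^1$ norm. By conservation of energy, a smooth solution therefore continues as long as it stays bounded.

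### Parameters

Fix
$$\varepsilon=10^{-3},\quad\gamma=10^{-6},\quad\kappa=\frac{\gamma}{p+2},\quad\delta=\frac{\gamma\kappa}{2p+1},\quad H=\frac{10^4}{\delta},$$
and put
$$R_j=\exp\exp(j^{2/3}),\qquad M_j=R_j^H,\qquad\Lambda_j=M_j^{10},$$
$$\beta_j=(\Lambda_j^{-2}R_j^{-23})^{1/q},\qquad c_j=\beta_j^{-1}M_j^{-1/2-\kappa}R_j^{-61}.$$
Then $M_j^{18.5}\le c_j^q\le M_j^{20}$, $R_{j+1}=R_j^{1+o(1)}$ and $R_{j+1}/R_j\to\infty$.

We use only levels $j\ge j_0$, with $j_0$ sufficiently large. Implicit constants may depend on $F$ and $\varphi$, but not on $j_0$.

## 2. Arithmetic preliminaries

Call a positive integer $K$ *generic* if the following holds. Whenever $D\in\mathbb Z[X]$ has degree at most 10 and coefficients of modulus at most $K^{1/100}$, and $D(K)$ is a perfect square, $D$ is a square in $\mathbb Q[X]$.

**Lemma 3.** *The number of non-generic $K\le x$ is $O(x^{2/3})$.*

*Proof.* There are $O(x^{0.11})$ polynomials $D$ to consider, none of them a square in $\mathbb Q[X]$. If $D=cE^2$ with $E\in\mathbb Q[X]$ and $c$ a non-square, then $D(K)$ is a square only at the zeros of $E$. Otherwise $y^2=D(K)$ is absolutely irreducible of degree $d=\max(2,\deg D)$. The relevant points lie in a square of side $O(x^{d/2+1/100})$, so there are $O(x^{0.51})$ of them by [2]. ∎

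**Lemma 4.** *There are generic odd primes $r_j\in[R_j,2R_j]$, $j\ge j_*$, such that $N_j=\prod_{j_*\le l<j}r_l$ has the following properties for all large $j$.*

*(a) $N_j$ is generic.*

*(b) If $N_i,N_{i'}\le N_j^{1-50\gamma}$, there are no integers $|k_0|,\dots,|k_5|\le N_j^{7\gamma}$ with $k_1+k_2\ne0$ and*
$$(N_j+k_1)^3+(k_2-N_j)^3+x^3+y^3+(k_5-x-y)^3=k_0,$$
*where $x=\pm N_i+k_3$ and $y=\pm N_{i'}+k_4$.*

*Proof.* Choose the $r_j$ independently and uniformly among the $R_j^{1-o(1)}$ generic primes in $[R_j,2R_j]$. The size of $N_j$ is deterministic up to a factor $2^j=N_j^{o(1)}$. By unique factorization, given $(r_l)_{l<i}$, each value of $N_j$ has probability at most $N_iN_j^{-1+o(1)}$. Hence (a) fails with probability at most $N_j^{-1/3+o(1)}$.

The equation in (b) is a nontrivial quadratic equation in $N_j$. Given $N_i$ and $N_{i'}$, it excludes at most $N_j^{42\gamma+o(1)}$ values. So (b) fails with probability at most $N_j^{-8\gamma+o(1)}$. Apply the Borel–Cantelli lemma. ∎

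Fix these sequences. We have $\log N_j\sim\frac32j^{1/3}\log R_j$, which has three consequences:

* $R_j=N_j^{o(1)}$.
* If $N_i\le N_{i'}\le N_i^{1+2\varepsilon}$, then $R_{i'}\le R_i^{1+3\varepsilon}$.
* A nonzero integer of modulus at most $N_j^2$ has $R_j^{o(1)}$ divisors. This follows from the divisor bound $\exp(O(\log n/\log\log n))$.

Quadruples below are unordered. A quadruple is *trivial* if it has the form $(x,-x,y,-y)$.

**Lemma 5.** *Let $K$ be large and generic. Let a nontrivial integer quadruple satisfy*
$$\Big|\sum n_l\Big|,\ \Big|\sum n_l^3\Big|\le K^{2\varepsilon},\qquad\min|n_l|\ge K^{1/2}.$$
*Suppose that two entries are $x=\rho_xK+\alpha_x$ and $y=\rho_yK+\alpha_y$, with integer coefficients of modulus at most $K^{2\varepsilon}$ and $\rho_x\rho_y\ne0$. Then the entries can be ordered so that $n_1=x$ and, with $a=n_1+n_2$ and $b=n_3+n_4$,*
$$a=-\rho^2b\ne0,\qquad n_3-n_4=\rho(n_1-n_2),\qquad\rho\in\mathbb Q\setminus\{0,\pm1\}. \tag{2.1}$$
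*Moreover, one of the following holds:*

* **(I)** *$y=n_2$ and $\rho_y=-\rho_x$;*
* **(II)** *$y=n_3$ and $\rho=\rho_y/\rho_x$.*

*Proof.* Replace $K$ by an indeterminate $X$ in $x$ and $y$. Keeping the two sums fixed, put
$$s(X)=\sum n_l-x(X)-y(X),\qquad t(X)=\sum n_l^3-x(X)^3-y(X)^3.$$
The other two entries $x',y'$ have sum $s(K)$ and sum of cubes $t(K)$. If $s(K)=0$, then $|x^3+y^3|\le K^{2\varepsilon}$, so $x+y=0$ and the quadruple is trivial. Hence $s(K)\neq0$.

The polynomial $D=3s(4t-s^3)$ has coefficients $O(K^{8\varepsilon})$, and $D(K)=(3s(K)(x'-y'))^2$. So $D=E^2$ with $E\in\mathbb Q[X]$. Then $w=E/(3s)$ is a polynomial of degree at most one, and $x',y'$ are the values of $(s\pm w)/2$ at $K$.

All four entries are thus values of affine polynomials $\ell_l$, with $\sum\ell_l$ and $\sum\ell_l^3$ constant. The slopes satisfy $\sum\rho_l=\sum\rho_l^3=0$. We may therefore order the entries so that $n_1=x$, $\rho_2=-\rho_1$, $\rho_4=-\rho_3$, and $y$ is $n_2$ or $n_3$. Then $a=\ell_1+\ell_2$ and $b=\ell_3+\ell_4$ are constants, and so is
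$$a(\ell_1-\ell_2)^2+b(\ell_3-\ell_4)^2.$$

If $\rho_3=0$, then $a=0$, and $|n_3^3+n_4^3|\le K^{2\varepsilon}$ forces $b=0$. Hence $\rho=\rho_3/\rho_1\ne0$ and $a=-\rho^2b\ne0$. Factoring the constant $(\ell_3-\ell_4)^2-\rho^2(\ell_1-\ell_2)^2$ gives $\ell_3-\ell_4=\rho(\ell_1-\ell_2)$. Finally, $\rho=\pm1$ would make the quadruple trivial. ∎

With $m=-\sum n_l$, the relations (2.1) imply
$$m=(\rho^2-1)b\ne0,\qquad n_3-\rho n_1=\tfrac12(1+\rho^3)b\ne0,\qquad\sum n_l^3=\tfrac14(a^3+b^3). \tag{2.2}$$

## 3. The frequency set

### Vertices and links

For $j\ge j_0$, take a set $\mathcal A_j$ of $L_j=\lceil R_j^{30}\rceil$ vertices of level $j$, called *rotors*. For each $A\in\mathcal A_j$, take $2L_{j+1}$ further vertices of level $j+1$, called its *anchors*. Join $A$ to its anchors and to all of $\mathcal A_{j+1}$. This graph has no triangles.

A vertex of level $j$ is identified with a frequency $N_j+\alpha$. Here $\alpha\in[M_j,2M_j]$ is a multiple of $(r_{j-1}^6-1)(r_j^6-1)$, to be chosen in Proposition 6.

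A *link* of level $j$ is a triple $e=(A,B,\sigma)$, where $A\in\mathcal A_j$ and $B$ is a neighbour of level $j+1$. We allow $\sigma=\pm1$ if $B$ is a rotor, and only $\sigma=1$ if $B$ is an anchor. There are $R_j^{60+o(1)}$ links of level $j$. With $r=r_j$, put
$$d=B-rA,\quad b_e=\frac{2d}{r^3+\sigma},\quad A_e=A+r^2b_e,\quad B_e=B-\sigma b_e,\quad m_e=(r^2-1)b_e. \tag{3.1}$$
Then $b_e$ is an even integer, $|d|\asymp rM_j$ and $|m_e|\asymp M_j$. The quadruple
$$\mathbf n_e=(A,-A_e,\sigma B,-\sigma B_e)$$
satisfies (2.1) with $\rho=\sigma r$ and $b=b_e$. Its sum is $-m_e$. Let $\Phi_e$ be its sum of cubes.

The *catalysts* of $e$, which are also said to have level $j$, are
$$m_{e,1}=m_e\quad(q=1),\qquad\qquad m_{e,1},\,m_{e,2}=\tfrac12(r^2-1\pm r)b_e\quad(q=2).$$
They sum to $m_e$. Put $\Delta_e=\Phi_e+\sum_lm_{e,l}^3=O(M_j^3)$. If $q=2$, then with $a=-r^2b_e$,
$$4\Delta_e=a^3+b_e^3+m_e^3-3ab_em_e=0, \tag{3.2}$$
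because $a+b_e+m_e=0$.

Let $\mathcal S_j$ consist of the vertices of level $j$, the $A_e$ for links of level $j$, and the $B_e$ for links of level $j-1$. It has $R_j^{60+o(1)}$ elements, each equal to $N_j+O(M_j)$. Put $\mathcal S=\bigcup_j\pm\mathcal S_j$.

### Active quadruples

A quadruple with largest modulus $N$ is a *near-resonance* if
$$\min|n_l|\ge N^{1-\varepsilon},\qquad\Big|\sum n_l\Big|,\ \Big|\sum n_l^3\Big|\le N^\varepsilon .$$
It is *active* if it is also nontrivial and has at least two entries in $\mathcal S$. Its *level* is the lowest level of those entries. Let $\mathcal S^*$ be the set of all entries of active quadruples. The quadruples $\pm\mathbf n_e$ are active, so $\mathcal S\subset\mathcal S^*$. We need two facts.

* **(A1)** There are at most $R_i^{121}$ active quadruples of level $i$.
* **(A2)** In such a quadruple, each entry outside $\mathcal S$ has modulus at most $M_i$ times the smallest modulus.

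To prove them, take entries $x,y\in\mathcal S$ of levels $i\le i'$. Then $N_{i'}\le N_i^{1+2\varepsilon}$, and Lemma 5 applies with $K=N_i$. In case (II), the pair $x,y$ determines the quadruple. In case (I), the numerator of $\rho$ divides $x+y$ and its denominator divides $x-y$, which leaves $R_i^{o(1)}$ choices. This proves (A1).

In both cases $\rho^2\le|a|\lesssim M_{i'}$ and $|b|\le 2N^\varepsilon$. So $|n_2|\asymp|n_1|$ and $|n_3|\asymp|n_4|\asymp|\rho n_1|$. Also, $|\rho|<1$ occurs only in case (I), where $n_1,n_2\in\mathcal S$. This proves (A2).

### A weight

We introduce three kinds of *generators*:

* any integer $n\ne0$, at cost $\langle n\rangle^H$;
* any $n\in\mathcal S^*$, at cost $\langle n\rangle^\delta$;
* plus or minus a catalyst of level $j$, at cost $c_j$.

Let $\omega(n)$ be the least product of costs over all representations of $n$ as a sum of generators, with $\omega(0)=1$. Then
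$$\omega(n+n')\le\omega(n)\omega(n'),\qquad\langle n\rangle^\delta\le\omega(n)\le\langle n\rangle^H,\qquad\omega(n)=\langle n\rangle^\delta\ \text{ on }\mathcal S^*. \tag{3.3}$$

**Proposition 6.** *The vertices can be chosen so that the following hold.*

*(a) The listed elements of $\mathcal S$ are distinct, and every $|b_e|/2$ is generic.*

*(b) The only active quadruples with at least three entries in $\mathcal S$ are the $\pm\mathbf n_e$.*

*(c) If an active quadruple of level $i$ has sum $-m$, then $\omega(m)\ge c_{i-2}^q$.*

*Proof.* Choose the vertices independently and uniformly among their allowed values. A vertex of level at least $i-1$ takes each value with probability at most $M_i^{-0.9}$. The same bound therefore holds for the vanishing of a nonzero affine function of such vertices. At each level $i$ we exclude at most $R_i^{500}$ events, each of probability $O(M_i^{-1/5})$. The total probability is less than one when $j_0$ is large.

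Each element of $\mathcal S$ is a linear form in one vertex or in two adjacent vertices. Call the point at which every vertex of level $j$ equals $N_j$ the *centre*. At the centre, all elements of $\mathcal S_j$ equal $N_j$. Up to sign, the forms supported on an edge $\{A,B\}$ are among
$$A,\quad A_\pm=A+\frac{2r^2d}{r^3\pm1},\qquad B,\quad B_\pm=B\mp\frac{2d}{r^3\pm1}. \tag{3.4}$$

**(a)** Distinct listed elements are distinct forms. By Lemma 3, $|b_e|/2$ is non-generic with probability $O(M_i^{2/3-0.9})$.

**(b)** Among three entries in $\mathcal S$, some pair is not in case (I). By the symmetry of (2.1), we may label the three entries $n_1,n_2,n_3$, with $\rho$ equal to the ratio $n_3/n_1$ at the centre. By (2.1) and (2.2),
$$(1-\rho^3)n_1+(1+\rho^3)n_2+2\rho^2n_3=0.$$
Exclude all such relations that are not identities between forms.

In an identity, every vertex that occurs must occur in at least two of the forms. As the graph has no triangles, all three forms are supported on one edge. Evaluating at the centre shows that $n_1,n_2$ have the same level and opposite signs. The pair $\{|n_1|,|n_2|\}$ then determines the quadruple up to sign, by (2.1).

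If this pair is $\{A,A_\pm\}$ or $\{B,B_\pm\}$, the quadruple is some $\pm\mathbf n_e$. If it is $\{A_+,A_-\}$, then $|n_3|=B+(1+o(1))d$. If it is $\{B_+,B_-\}$, then $|n_3|=A+(1\pm2+o(1))d/r$. The last two cases contradict (3.4).

**(c)** *Step 1: few integers are cheap.* Let $\mathcal E_i$ be the set of integers that have a representation of cost at most $M_i^{20}$ with no catalyst of level $\ge i-2$. The elements of $\mathcal S^*$ in such a representation have size $N_i^{o(1)}$. Hence $\mathcal E_i$ depends only on the vertices of level $\le i-2$. We condition on these vertices.

By (A1) and $c_j\ge M_j^9$, the sum of $(\text{cost})^{-10/H}$ over all generators is bounded. Therefore
$$\#\mathcal E_i\le(M_i^{20})^{10/H}\prod_{\text{generators}}\big(1-(\text{cost})^{-10/H}\big)^{-1}\lesssim R_i^{200}.$$
The elements of $\mathcal E_i$ have size $R_i^{O(1)}$.

If $\omega(m)<c_{i-2}^q$, then $m=m'+k$ with $k\in\mathcal E_i$. Here either $m'=0$, or $q=2$ and $\pm m'$ is a catalyst of some level $l\ge i-2$ with $c_l<c_{i-2}^2$. There are at most $R_i^{121}$ choices of $m'$.

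*Step 2: excluding coincidences.* Fix $k$, the form $m'$, and the forms $x,y\in\mathcal S$, as in the proof of (A1). Put $\xi=y-(\rho_y/\rho_x)x$. This is a linear form in the unconditioned vertices, and it vanishes at the centre. Its value is nonzero by (2.1) and (2.2). Those relations also give:

* in case (I), $\xi=a$, and $\xi(\xi+m'+k)=-ab$ is a nonzero square;
* in case (II), $m'+k=\lambda_0\xi$, where $\lambda_0=2(\rho^2-1)/(1+\rho^3)$.

In case (II), exclude the equation unless it is an identity.

In case (I), choose a vertex that occurs in $\xi$, and write $m'+k=\lambda\xi+k'$ with $k'$ independent of that vertex. The numerator and denominator of $\lambda$ have size $R_i^{O(1)}$. Suppose $k'$ is not identically zero, and exclude the event $k'=0$. The squarefree part of $\xi$ divides $m'+k$. It therefore divides the nonzero integer obtained by multiplying $k'$ by the denominator of $\lambda$. Since $|\xi|\lesssim M_i$, this leaves $R_i^{o(1)}M_i^{1/2}$ values of $\xi$ once the other vertices are fixed. We exclude these too.

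*Step 3: no identity occurs.* It remains to rule out that $m'+k=\lambda\xi$ identically, with $1+\lambda$ a rational square in case (I), or $\lambda=\lambda_0$ in case (II).

Since $m\ne0$, we have $\lambda\ne0$. Thus $m'\ne0$ and $q=2$. Since $\xi$ vanishes at the centre, it involves at least two vertices. So it involves exactly the two vertices $A,B$ of $m'$, and $k=0$. Any other vertex in $x$ or $y$ would occur in both and create a triangle. Hence $\pm x,\pm y$ are in the list (3.4), and
$$m'=\pm\frac{r^2\pm r-1}{r^3\pm1}\,d,$$
with independent signs.

In case (II), (3.4) gives $|\lambda_0\xi|=(2+o(1))|d|/r$. But $|m'|=(1+o(1))|d|/r$, a contradiction.

In case (I) there are four possibilities. Regard $1+\lambda=1+m'/\xi$ as a rational function of $r$.

| $\pm\xi/d$ | behaviour of $1+\lambda$ |
|---|---|
| $2r^2/(r^3\pm1)$ | tends to $1/2$ or $3/2$ at infinity |
| $2/(r^3\pm1)$ | $\sim\pm r^2/2$ at infinity |
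| $4r^2/(r^6-1)$ | $\sim\pm r^3/4$ at infinity |
| $4r^3/(r^6-1)$ | has a pole of order three at $0$ |

None of these finitely many functions is a square in $\mathbb Q(r)$. In each case the product of numerator and denominator has degree at most 10. Since $r_j$ is generic, the value at $r_j$ is not a rational square. ∎

Fix such a choice. If $\mu$ is a catalyst of a link $e$ of level $j$, then (c) and (3.3) give
$$\omega(\mu)\ge \omega(m_e)/c_j^{q-1}\ge c_jR_j^{-o(1)}. \tag{3.5}$$
In particular, no catalyst lies in $\mathcal S^*$.

## 4. The normal form

### The data

For $n\in\mathcal S_j$ put $I_n^0=\Lambda_j$ and $\phi_n^0=0$, except that
$$I^0_{A_e}=\Lambda_j-\frac{2\Delta_e}{g_0},\qquad\phi^0_{A_e}=\chi_e\operatorname{sgn}(g_0h_0)\frac\pi2 .$$
Here $\chi_e=1$ if $e$ ends at an anchor, and $\chi_e=-1$ otherwise. Put $\eta_j=R_j^{-9}$.

Define the real function $u_0$ by adding the following Fourier modes, and their conjugates, to $\varphi$.

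* Each frequency that is a catalyst of level $j$ has coefficient $\beta_j$.
* Each $n\in\mathcal S_j$ has coefficient
$$n^{-1/2}\big(I_n^0-2P_n(0)/g_0\big)^{1/2}e^{i(\phi_n^0+\theta_n(0))},$$
where $P_n(0)=\theta_n(0)=\eta_j$ for rotors, and $P_n(0)=\theta_n(0)=0$ otherwise.

For every $s<1/2$, we have $\|u_0-\varphi\|_{\mathbb A^s}\to0$ as $j_0\to\infty$.

For $J>j_0$ and $\alpha\in[0,1]$, define a trigonometric polynomial $u_0^{J,\alpha}$ as follows. Keep $\varphi$, together with the quadruples and catalysts of the links of level $<J$. Then change $\theta_A(0)$ to $\alpha$ for all $A\in\mathcal A_J$. As $J\to\infty$, $u_0^{J,\alpha}\to u_0$ in $\mathbb A^s$ for every $s<1/2$, uniformly in $\alpha$.

Let $u=u^{J,\alpha}$ be the corresponding smooth solution. All estimates below are uniform in $J$ and $\alpha$.

### Interactions

Put
$$v(t,x)=u\Big(t,\,x-\int_0^t\operatorname{av}F'(u)\Big),\qquad\hat v(t,n)=e^{in^3t}z_n(t).$$
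Then $v_t+v_{xxx}=\partial_x\big(F(v)-v\operatorname{av}F'(v)\big)$. If $F(u)=\sum F_\ell u^\ell$, this reads
$$\dot z_n=in\sum_{\ell=2}^p\ \sum_{n_1+\dots+n_\ell=n}F_\ell\,\big(1-\#\{l:n_l=n\}\big)\,e^{i\Phi t}\prod_lz_{n_l},\qquad\Phi=\sum_l n_l^3-n^3. \tag{4.1}$$

An *interaction* is a term of (4.1) with nonzero coefficient. It has *output* $n$ and *inputs* $n_l$. If one input equals the output, then so does a second.

List the entries $-n,n_1,\dots,n_\ell$ by decreasing modulus as $\nu_1,\nu_2,\dots$, padded with zeros. Put
$$N=|\nu_1|\asymp|\nu_2|,\qquad\Pi=\prod_{l\ge3}\langle\nu_l\rangle,\qquad\mathfrak m=\frac{n^2}{N\Pi^{1/2}}\asymp\frac{|n|^{3/2}}{\prod_l\langle n_l\rangle^{1/2}}.$$
Since $\sum\nu_l=0$,
$$\Phi=3\nu_1\nu_2\nu_3+O(N^2|\nu_4|). \tag{4.2}$$
With $S=\nu_1+\nu_2$ and a small constant $c>0$, we also have
$$N^2|S|\lesssim|\Phi|+|\nu_3\nu_4\nu_5|\qquad\text{if }|\nu_3|\le cN. \tag{4.3}$$
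Indeed, $|\nu_1^3+\nu_2^3|\ge\frac34N^2|S|$. The bounds $|\nu_3+\nu_4|\lesssim|S|+|\nu_5|$ and $|\nu_3|\lesssim|S|+|\nu_4|$ give $|\sum_{l\ge3}\nu_l^3|\lesssim\nu_3^2|S|+|\nu_3\nu_4\nu_5|$.

Every interaction satisfies
$$|\Phi|\gtrsim N^2\quad\text{or}\quad\Pi\gtrsim n^2. \tag{4.4}$$
For $S\ne0$ this follows from (4.2) and (4.3). If $S=0$, then $\nu_3,\nu_4,\dots$ sum to zero and one of them has modulus $|n|$. So $|\nu_4|\gtrsim|\nu_3|\ge|n|$.

Fix a large constant $n_*$, and divide the interactions into three classes.

* *High–low:* $|n|\ge n_*$, and all inputs but one have modulus at most $|n|^{1/10}$.
* *Good:* not high–low, and either $N\le n_*^2$ or $\mathfrak m\langle\Phi\rangle^{-1/2}\le N^{-\gamma}$.
* *Critical:* all others.

For a critical interaction, the first alternative in (4.4) would give $\Pi\lesssim N^{2\gamma}$ and $|n|\gtrsim N^{1-\gamma}$, which would make it high–low. So the second alternative holds, and
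$$\mathfrak m\lesssim1,\qquad|n|\gtrsim N^{1-\gamma},\qquad|\Phi|\lesssim N^{2\gamma},\qquad\Pi\le N^{2+2\gamma}. \tag{4.5}$$

Let $\Pi'$ be the product of $\langle n_l\rangle$ over the inputs outside $\mathcal S$. Call a critical interaction *dangerous* if either $n\notin\mathcal S$ and $\Pi'\le N^{1+\gamma}$, or $n\in\mathcal S$ and $\Pi'\le N^\gamma$.

**Lemma 7.** *In a dangerous interaction, $|\nu_5|\le|n|^{1/10}$. The quadruple $(\nu_1,\dots,\nu_4)$ has the following form.*

* *If $n\in\mathcal S$, it is $(n,n,-n,-n)$ or some $\pm\mathbf n_e$.*
* *If $n\notin\mathcal S$, it is active and has exactly two entries in $\mathcal S$.*

*Proof.* Suppose first that $|\nu_3|<N^{1-60\gamma}$. Then $-n\in\{\nu_1,\nu_2\}$ and $S\ne0$. By (4.3) and (4.5),
$$|\nu_3\nu_4\nu_5|\gtrsim N^2,\qquad|S|+|\nu_6|+|\nu_3+\nu_4+\nu_5|\lesssim N^{2\gamma}.$$
Hence $|\nu_5|\gtrsim N^{120\gamma}$ and $|\nu_4\nu_5|\gtrsim N^{1+60\gamma}$.

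A signed sum of three of the $N_i$ is an odd multiple of the smallest one. So $\nu_3,\nu_4,\nu_5$ cannot all lie in $\mathcal S$. Thus $\Pi'\gtrsim N^{120\gamma}$, and therefore $n\notin\mathcal S$. Now $\Pi'\le N^{1+\gamma}$ forces the largest input, and two of $\nu_3,\nu_4,\nu_5$, to lie in $\mathcal S$. This contradicts Lemma 4(b).

So $|\nu_3|\ge N^{1-60\gamma}$. By (4.2) and (4.5), $|\nu_4|\gtrsim|\nu_3|$ and $|\nu_5|\lesssim N^{122\gamma}$. The four largest entries form a near-resonance containing $-n$. If it is trivial, it equals $(n,n,-n,-n)$, because a second input must equal $n$. The bound on $\Pi'$ puts all four entries in $\mathcal S$ if $n\in\mathcal S$, and at least two otherwise. Apply Proposition 6(b). ∎

### The a priori estimate

On $[0,T]$, with $T\le1$, we use the algebra norm $\|f\|_*=\|f\|_\infty+T^{1/2}[f]_{C^{1/2}}$. It satisfies
$$\Big\|\int_0^te^{i\Phi t'}f(t')\,dt'\Big\|_*\lesssim T^{1/2}\langle\Phi\rangle^{-1/2}\|f\|_*. \tag{4.6}$$
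The case $\Phi=0$ is immediate. Otherwise, split an interval of length $\tau$ into periods of $e^{i\Phi t}$ and a remainder. The integral over the interval is then
$$O\big(\tau|\Phi|^{-1/2}[f]_{C^{1/2}}+\min(\tau,|\Phi|^{-1})\|f\|_\infty\big)=O\big(\tau^{1/2}|\Phi|^{-1/2}\|f\|_*\big).$$

Define
$$X=\sum_n\omega(n)\langle n\rangle^{1/2-\kappa}\|z_n\|_*,\qquad Y=\sum_{n\notin\mathcal S}\omega(n)\langle n\rangle^{1/2+\kappa}\|z_n\|_\infty .$$
Let $V_m$ be the Fourier coefficients of $F'''(v)$. Put
$$g=V_0,\qquad h=\operatorname{av}F^{(3+q)}(v),\qquad\zeta_n=|n|^{1/2}z_n,\qquad E_e=e^{i\Phi_et}V_{m_e}\prod_{\nu\in\mathbf n_e}\frac{\zeta_\nu}{|\nu|^{1/2}}.$$
Note that $\zeta_{-n}=\bar\zeta_n$. We write $e\ni n$ if $n$ or $-n$ is an entry of $\mathbf n_e$. In derivatives of $E_e$, the factor $V_{m_e}$ is treated as a coefficient.

**Proposition 8.** *There is $T=T(F,\varphi)>0$ such that, for large $j_0$, the solution exists on $[0,T]$ and has the following properties.*

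*(i) $X+Y\lesssim1$, $|\zeta_n|^2\le2\Lambda_j$ on $\mathcal S_j$, and $g/g_0,\,h/h_0\in[\frac12,2]$.*

*(ii) For $n\notin\mathcal S^*$, $\ |z_n(t)-z_n(0)|\lesssim\omega(n)^{-1}\langle n\rangle^{-1/2-\kappa-\delta}$.*

*(iii) For $n\in\mathcal S_j$ there are $C^1$ functions $w_n=\zeta_n+O(n^{-\delta})$, with $w_n(0)=\zeta_n(0)$, such that*
$$\dot w_n=-\tfrac i2g|w_n|^2w_n+in^2\sum_{e\ni n}\partial_{\bar w_n}(E_e+\bar E_e)+O(n^{-\delta/2}). \tag{4.7}$$
*Here $E_e$ is evaluated at $w$. The last two terms together have modulus at most $M_j^{-2}$.*

*Proof.* At time zero, $X$ and $Y$ are bounded by a constant $C_0=C_0(F,\varphi)$. Indeed, the catalysts contribute $\sum_j R_j^{-1+o(1)}$, and $\mathcal S$ contributes $\sum_j N_j^{\delta-\kappa+o(1)}$ to $X$.

We use a continuity argument. Assume on $[0,T]$ that $X,Y\le2C_0$ and that $|\zeta_n|^2\le2\Lambda_j$ on each $\mathcal S_j$. These quantities are finite and continuous in $T$, since $u$ is smooth and $\omega$ grows polynomially. We will improve all three bounds. As $\|u\|_\infty\le X$, this also proves existence.

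Say that a family of functions $(f_n(t))$ is $\mathcal O(\tau)$ if
$$\sum_n\omega(n)\langle n\rangle^{1/2+\tau}\|f_n\|_\infty\lesssim1.$$
Let $\mathsf a$ denote a finite sum of convolution powers of $(\|z_k\|_\infty)_k$, with the zeroth power allowed. It may change from line to line. By (3.3), $\mathsf a$ is $\mathcal O(-\kappa)$.

Put $W(k)=\omega(k)\langle k\rangle^{1/2+\kappa}$ off $\mathcal S$, and $W(k)=\omega(k)\langle k\rangle^{1/2-2\delta}$ on $\mathcal S$. Our assumptions give
$$\sum_kW(k)\|z_k\|_\infty\lesssim1. \tag{4.8}$$
We now estimate the contribution of each class of interactions to $z_n(t)-z_n(0)$.

*Step 1: good interactions.* We have $(p+2)\kappa=\gamma$. By (4.6) and the bound on $X$, the contribution is $O(T^{1/2})$ in the norm $\sum\omega(n)\langle n\rangle^{1/2+2\kappa}\|\cdot\|_*$.

*Step 2: the bound on $X$.* High–low interactions have $|n|\langle\Phi\rangle^{-1/2}\lesssim1$, so (4.6) applies with no loss. For critical interactions use (4.5) and (4.8). The resulting multiplier is $\lesssim\mathfrak m\,|n|^{-\kappa}N^{2p\delta}\lesssim1$. Together with Step 1, this gives
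$$\sum_n\omega(n)\langle n\rangle^{1/2-\kappa}\|z_n-z_n(0)\|_*\lesssim T^{1/2}. \tag{4.9}$$
This improves the bound on $X$ for small $T$. It also shows that $v$ is uniformly close to $\varphi$ when $T$ is small and $j_0$ is large. The bounds on $g$ and $h$ follow.

*Step 3: smoothing for high–low interactions.* Fix $n$. Let $v^\flat$ be the part of $v$ with frequencies of modulus at most $|n|^{1/10}$, and let $Q_k$ be the Fourier coefficients of $F'(v^\flat)$. The high–low terms sum to
$$in\sum_{k\ne0}Q_ke^{i\Omega_kt}z_{n-k},\qquad\Omega_k=(n-k)^3-n^3=-3kn(n-k)-k^3.$$
We have $|Q_k|\lesssim\mathsf a_k$, $|\dot Q_k|\lesssim|n|^{3/10}\mathsf a_k$ and $|\dot z_k|\lesssim|k|\mathsf a_k$. After an integration by parts, the contribution is
$$-\int_0^t\sum_{k\ne0}\frac n{\Omega_k}Q_ke^{i\Omega_kt'}\dot z_{n-k}\,dt'+O(|n|^{-1/2}\mathsf a_n).$$
Insert (4.1) for $\dot z_{n-k}$, and note that $n(n-k)/\Omega_k=-1/(3k)+O(|n|^{-1})$.

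Consider first the terms of $\dot z_{n-k}$ with two inputs larger than $|n|^{1/10}$. The weight on the second largest input gains a factor $|n|^{-1/25}$. So these terms contribute $\mathcal O(\frac1{25}-\kappa)$. Up to $O(|n|^{-1}\mathsf a_n)$, the remaining terms give
$$\frac i3\int_0^t\sum_{k,l\ne0}\frac{Q_kQ_l}{k}\,e^{i\Omega_{k+l}t'}z_{n-k-l}\,dt'.$$
The part with $k+l=0$ vanishes, because $\sum_{k\ne0}Q_kQ_{-k}/k=0$. In the other part $|\Omega_{k+l}|\gtrsim n^2$, and a second integration by parts gives $O(|n|^{-1}\mathsf a_n)$. Hence the high–low contribution is $\mathcal O(2\kappa)$.

*Step 4: critical interactions that are not dangerous.* By (4.8), the multiplier for an $\mathcal O(\tau)$ bound is $\lesssim N^{\tau+2p\delta}(\Pi')^{-\kappa}$. Recall that $(2p+1)\delta=\gamma\kappa$. So the contribution is $\mathcal O(\kappa+\delta)$ for outputs off $\mathcal S$, and $\mathcal O(\delta)$ for outputs in $\mathcal S$.

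*Step 5: dangerous interactions with $n\notin\mathcal S$.* By Lemma 7, the four largest entries form an active quadruple $(-n,n',x,y)$, of some level $i$. Here $x,y\in\mathcal S$ and $n,n'\in\mathcal S^*\setminus\mathcal S$. Let $-m$ be its sum. The sum over the remaining inputs is $\lesssim\mathsf a_m\lesssim\omega(m)^{-1}\le M_i^{-18}$, by Proposition 6(c). By (A2) and (3.3),
$$W(n)\,|n|\,|z_{n'}z_xz_y|\lesssim\frac{W(n)}{W(n')}\,\frac{|n|}{|xy|^{1/2}}\,M_i^{10.1}\lesssim M_i^{12.1}.$$
By (A1), the total contribution to $Y$ is $O(\sum_{i\ge j_0}M_i^{-5})$.

No such terms occur for $n\notin\mathcal S^*$. Thus Steps 1, 3 and 4 prove (ii). Next, use (4.9) for $|n|\le K$, and Steps 1 and 3–5 for $|n|>K$. This gives
$$Y\le C_0+C\Big(T^{1/2}K^{2\kappa}+K^{-\delta}+\sum_{i\ge j_0}M_i^{-5}\Big).$$
Choosing $K$ large, then $T$ small and $j_0$ large, improves the bound on $Y$.

*Step 6: outputs $n\in\mathcal S_j$.* Call an interaction *principal* if its four largest entries contain $-n$ and form $(n,n,-n,-n)$ or some $\pm\mathbf n_e$, and all its other entries have modulus at most $|n|^{1/10}$.

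All dangerous interactions with output $n$ are principal, and no high–low interaction is. The estimates in Steps 1 and 4 were termwise. So the non-principal interactions contribute $O(n^{-\delta})$ to $\zeta_n$.

Now sum the principal interactions. Placing three distinct inputs in the monomials of $F$ produces $F'''(v^\flat)$. The inputs $n,n,-n$ carry an extra factor $\frac12(1-2)=-\frac12$. Replacing $v^\flat$ by $v$ costs $n^{-1/25+o(1)}$. Therefore
$$\zeta_n(t)=\zeta_n(0)+\int_0^t\Big(-\tfrac i2g|\zeta_n|^2\zeta_n+in^2\sum_{e\ni n}\partial_{\bar\zeta_n}(E_e+\bar E_e)\Big)dt'+O(n^{-\delta}).$$
Let $w_n$ be the right side without the error term. The coefficients, the variables and the number of terms in the integrand are all at most $n^{o(1)}$. This gives (4.7).

For $e\ni n$ we have $|V_{m_e}|\lesssim\omega(m_e)^{-1}\le M_j^{-18}$. The coupling term in (4.7) is therefore at most $R_j^{32}\Lambda_j^{3/2}M_j^{-18}=o(M_j^{-2})$. This proves (iii). It follows that $\big||w_n(t)|-|w_n(0)|\big|\le M_j^{-2}$, which improves the bound on $|\zeta_n|^2$ and closes the argument. ∎

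## 5. Reduction to a chain of rotors

We first identify the coupling coefficients.

**Lemma 9.** *For a link $e$ of level $j<J$, put $U_e=\beta_j^{-q}\exp\big(-it\sum_lm_{e,l}^3\big)V_{m_e}$. Then*
$$\sup_{t\le T}\Big|\int_0^t(U_e-h)\,dt'\Big|\le R_j^{-100}.$$

*Proof.* Write $M=M_j$ and $m_l=m_{e,l}$. By Proposition 8(ii) and (3.5),
$$z_{m_l}=\beta_j\big(1+O(R_j^{62}M^{-\delta})\big). \tag{5.1}$$
If $q=1$, then $V_{m_e}=h\,\hat v(m_e)$, and the lemma follows.

Let $q=2$. Expand $V_{m_e}$ as a sum over tuples $(k_l)$ with $\sum k_l=m_e$. Call a tuple *main* if it consists of $m_1$, $m_2$ and entries of modulus at most $M^{1/10}$. The main tuples sum to $\hat v(m_1)\hat v(m_2)(h+O(M^{-1/25}))$. By (5.1), they contribute $h+O(R_j^{-200})$ to $U_e$.

Put $\Psi=\sum k_l^3-m_1^3-m_2^3$. We claim that every other tuple satisfies
$$\langle\Psi\rangle\prod\langle k_l\rangle\ge M^{2+100\gamma}. \tag{5.2}$$
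Suppose not. Order the $k_l$ by decreasing modulus, padded with zeros. Then
$$M^3\asymp|3m_em_1m_2-\Psi|=\Big|m_e^3-\sum k_l^3\Big|\lesssim k_1^2|k_2|.$$
Since $|k_1|\lesssim M+|k_2|$, we get $|k_2|\gtrsim M$. Hence $|\Psi|+|k_3|\lesssim M^{100\gamma}$.

If $(k_1,k_2,-m_1,-m_2)$ were nontrivial, Lemma 5 would apply with $K=|b_e|/2$, $x=-m_1$, $y=-m_2$ and $\alpha_x=\alpha_y=0$. Case (I) is impossible, because $x$ and $y$ have the same sign. Case (II) gives $y-\rho x=0$, contrary to (2.2). So the quadruple is trivial and the tuple is main. This proves (5.2).

By (4.6), (5.2) and the bound on $X$, the other tuples contribute to $\int_0^tU_e$ at most
$$C\beta_j^{-2}\omega(m_e)^{-1}M^{-(2+100\gamma)(1/2-\kappa)}\le R_j^{123}M^{-49\gamma}\le R_j^{-200}.\qquad∎$$

We now remove the resonant phase shift. Call $n\in\mathcal S_j$ *excited* if $w_n(0)\ne0$. For excited $n$, Proposition 8(iii) gives $|w_n|^2=\Lambda_j(1+O(M_j^{-6}))$. Define real $C^1$ functions $P_n,\theta_n$, with the initial values prescribed in Section 4, by
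$$P_n=-\frac{g_0}2\big(|w_n|^2-I_n^0\big),\qquad w_n=|w_n|\exp i\Big(\phi_n^0+\theta_n-\frac{I_n^0}2\int_0^tg\Big).$$

**Proposition 10.** *Put $\mu_j=|g_0h_0|\beta_j^q\Lambda_j\Lambda_{j+1}/r_j=R_j^{-24+o(1)}$. For $A\in\mathcal A_j$ with $j_0\le j\le J$,*
$$\begin{aligned}\theta_A(t)&=\theta_A(0)+\int_0^t\frac g{g_0}P_A\,dt'+\mathrm{err},\\ P_A(t)&=\eta_j+\int_0^t\big(f_j\cos\theta_A+\tilde f_j\sin\theta_A\big)\,dt'+\mathrm{err},\end{aligned} \tag{5.3}$$
*where $|\mathrm{err}|\le R_j^{-10}$. Here $f_J=\tilde f_{j_0}=0$, and otherwise*
$$f_j=\frac{2h}{h_0}\,\mu_j\sum_{B\in\mathcal A_{j+1}}(1-\cos\theta_B),\qquad\tilde f_j=\frac{2h}{h_0}\,r_{j-1}^2\mu_{j-1}\sum_{Z\in\mathcal A_{j-1}}\sin\theta_Z .$$

*Proof.* Let $n\in\mathcal S_j$ be excited, and let $s_{e,n}$ be the sign with which it occurs in $\mathbf n_e$. By (4.7),
$$\dot\theta_n=\frac g{g_0}P_n+O(M_j^{-6}),\qquad\dot P_n=-g_0n^2\sum_{e\ni n}s_{e,n}\operatorname{Im}E_e+O(n^{-\delta/3}).$$

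A link of level $J$ contains three unexcited modes, each with $|w|\le M_J^{-2}$. These links contribute $O(M_J^{-1})$ to $\dot P_n$ in total.

For a link of level $l<J$, put $\psi_e=\theta_A-\theta_{A_e}+\sigma(\theta_B-\theta_{B_e})$. The four phase shifts in $E_e$ add up to $-(\Delta_e/g_0)\int_0^tg$. This equals $-\Delta_et$. Indeed, if $p=4$, then $g\equiv g_0$ by conservation of the mean. If $p\ge5$, then $\Delta_e=0$ by (3.2). So the shifts cancel the linear phase exactly, and
$$E_e=\beta_l^q\frac{\Lambda_l\Lambda_{l+1}}{N_lN_{l+1}}U_eG_e,\qquad G_e=\big(1+O(M_l^{-5})\big)e^{i(\psi_e-\phi^0_{A_e})}.$$
Moreover $|\dot G_e|\lesssim1+\max|P_{n'}|$, where $n'$ runs over the four modes of $e$.

Assume for the moment that $|P_n|\le R_j^9$ for all excited $n\in\mathcal S_j$ and all $j$. By Lemma 9 and an integration by parts, the link $e$ contributes to $P_n(t)-P_n(0)$ the amount
$$\frac{N_j^2}{N_l^2}\,\mu_l\Big(s_{e,n}\chi_e\int_0^t\frac h{h_0}\cos\psi_e\,dt'+O(R_l^{-90})\Big). \tag{5.4}$$
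The prefactor is at most $R_j^{-22+o(1)}$, and $n$ lies in at most $R_j^{30+o(1)}$ links. Hence $|P_n|\le R_j^{8+o(1)}$. By continuity, the assumption holds on all of $[0,T]$.

A mode that is not a rotor lies in only one link. It therefore satisfies $|P_n|+|\theta_n|\le R_j^{-21}$. Deleting these angles from the $\psi_e$ changes the equation of a rotor by $O(R_j^{-12})$.

It remains to sum (5.4). To each pair $A\in\mathcal A_l$, $B\in\mathcal A_{l+1}$, assign its two links and two of the anchors of $A$. The resulting terms for $A$ and for $B$ are, respectively,
$$2\cos\theta_A-\cos(\theta_A+\theta_B)-\cos(\theta_A-\theta_B)=2\cos\theta_A(1-\cos\theta_B),$$
$$-\cos(\theta_A+\theta_B)+\cos(\theta_A-\theta_B)=2\sin\theta_A\sin\theta_B .$$
This gives (5.3). ∎

## 6. Dynamics of the chain

The coefficients in (5.3) satisfy
$$\mu_jL_{j+1}=R_j^{6+o(1)},\qquad r_{j-1}^2\mu_{j-1}L_{j-1}=R_j^{8+o(1)}.$$
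Put $\tau_j=\sum_{l\ge j}R_l^{-1/2}$, and take $j_0$ so large that $\tau_{j_0}<\min(T,1/10)$.

**Lemma 11.** *If $\alpha=0$, then $|P_A|\le2\eta_j$ on $[0,T]$ for all $A\in\mathcal A_j$ and $j\le J$.*

*Proof.* Suppose that $|\theta_A|\le10\eta_j$ for all rotors up to some time. Up to that time, the integrand in the second line of (5.3) is at most $R_j^{8+o(1)}\eta_j^2=o(\eta_j)$ in modulus. So $|P_A|\le2\eta_j$, and then $|\theta_A|\le6\eta_j$. Conclude by continuity. ∎

**Lemma 12.** *If $\alpha=1$ and $j_0\le j<J$, then $P_A(t)\ge2$ for some rotor $A$ of level at most $j$ and some $t\le\tau_j$.*

*Proof.* Let $t_j$ be the first time at which a rotor of level at most $j$ has angle $1$. Put $t_j=T$ if there is no such time. Then $t_J=0$ and $t_{j+1}\le t_j$. Let $j<J$.

*Positivity.* As long as all angles of level at most $j$ lie in $[0,1]$, the forces on those rotors in (5.3) are nonnegative. Hence $P_A,\theta_A\ge\eta_l/2$ for $A\in\mathcal A_l$ and $l\le j$. By continuity, this holds on all of $[0,t_j]$.

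*Comparison.* If $A,A'$ have the same level $l\le j$, then $\theta_{A'}<2\theta_A$ on $[0,t_j]$. Indeed, up to a first time of equality we have $\sin\theta_{A'}\le2\sin\theta_A$ and $\cos\theta_{A'}\le1\le2\cos\theta_A$. Then (5.3) gives $2P_A-P_{A'}>0$. It follows that $2\theta_A-\theta_{A'}\ge\eta_l-3R_l^{-10}>0$, so equality never occurs.

*Propagation.* We claim that $t_j\le t_{j+1}+R_j^{-1/2}$. Put $t_*=t_{j+1}$ and $\tau=R_j^{-5}$. We may assume that $t_j>t_*+\tau$.

Then some rotor of level $j+1$ has angle $1$ at time $t_*$. Hence $\theta_B(t_*)\in[\frac12,1]$ for all $B\in\mathcal A_{j+1}$. This follows from the comparison if $j+1<J$, and from the initial condition if $j+1=J$. The forces on these rotors are at most $R_j^{8+o(1)}$. So on $[t_*,t_*+\tau]$,
$$\theta_B(t)=\theta_B(t_*)+P_B(t_*)\int_{t_*}^t\frac g{g_0}\,dt'+o(1).$$

The mean of $1-\cos$ over any interval with an endpoint in $[\frac12,1]$ is bounded below by a positive absolute constant. Thus, whatever the value of $P_B(t_*)$,
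$$\int_{t_*}^{t_*+\tau}(1-\cos\theta_B)\,dt\gtrsim\tau .$$
Summing over $B$ gives $\int_{t_*}^{t_*+\tau}f_j\,dt\ge R_j^{1-o(1)}$. By positivity, $P_A\ge R_j^{1-o(1)}$ on $[t_*+\tau,t_j]$ for every $A\in\mathcal A_j$. Since $\theta_A(t_j)\le1$, we get $t_j-t_*-\tau\le R_j^{-1+o(1)}$. This proves the claim.

Summing the claim gives $t_j\le\tau_j<T$. So some rotor $A$ of level at most $j$ reaches the angle $1$ by time $\tau_j<1/10$. The first line of (5.3) then forces $P_A\ge2$ at some earlier time. ∎

### Proof of Theorem 1

By Proposition 8(i), for every $s<1/2$,
$$\sup_{J,\alpha}\ \sum_n\langle n\rangle^s\sup_{t\le T}\big|\widehat{u^{J,\alpha}}(t,n)\big|<\infty .$$
By (1.1), each Fourier coefficient is Lipschitz in time, uniformly in $J$ and $\alpha$. By the Arzelà–Ascoli theorem, every sequence $u^{J,\alpha_J}$ with $J\to\infty$ has a subsequence that converges in $C([0,T];\mathbb A^s)$ for all $s<1/2$. In particular the convergence is uniform. So the limit is a distributional solution of (1.1) with datum $u_0$.

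For $A\in\mathcal A_j$, put
$$D_A(u,t)=\frac{|g_0|}2\,\Big|A\,|\hat u(t,A)|^2-\Lambda_j\Big| .$$
For the smooth solutions and $j\le J$, this differs from $|P_A(t)|$ by $O(N_j^{-\delta/2})$.

Let $u$ be a limit with $\alpha_J=0$, and let $\tilde u$ be a limit with $\alpha_J=1$. By Lemma 11, $D_A(u,t)\le\frac12$ for all rotors $A$ and all $t\le T$. By Lemma 12, for every $j\ge j_0$,
$$\max_{t\le\tau_j}\ \max_{A\in\mathcal A_{j_0}\cup\dots\cup\mathcal A_j}D_A(\tilde u,t)\ge1 .$$
This inequality passes to the limit because it involves finitely many modes. Since $\tau_j\to0$, part 2 follows.

For part 1, put $\mathcal D(u)=\max_{t\le T}\max_{A\in\mathcal A_{j_0}}D_A(u,t)$. By the local theory, $\alpha\mapsto\mathcal D(u^{J,\alpha})$ is continuous. It is at most $\frac12$ at $\alpha=0$ and at least $1$ at $\alpha=1$. Given $y\in[\frac12,1]$, choose $\alpha_J$ with $\mathcal D(u^{J,\alpha_J})=y$. A subsequential limit is a solution with datum $u_0$ and $\mathcal D=y$. Different values of $y$ give different solutions.

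Finally, $T$ does not depend on $j_0$, and $u_0\to\varphi$ in $\mathbb A^{s_0}$ as $j_0\to\infty$. ∎
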